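# The cutoff profile of the one-dimensional Ising model, for all couplings and all initial states

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the total variation distance to equilibrium of heat-bath Glauber dynamics for the zero-field ferromagnetic Ising model on a cycle or a path. The couplings, update rates and initial state are arbitrary. The error is at most $Ce^{-ct/t_{\rm rel}}$, with absolute constants. This gives the limit profile for the Ising model on the cycle, and it proves that Peres' product condition characterizes cutoff for all such chains. The main tool is a Pfaffian formula for every coefficient of the time-$t$ density in an orthogonal basis.

## 1. Introduction

Let $n\ge3$, and identify $\mathbb Z/n\mathbb Z$ with $[n]=\{1,\dots,n\}$. Given couplings $J_i\ge0$, put
$$\pi(\sigma)\propto\exp\Big(\sum_i J_i\sigma_{i-1}\sigma_i\Big),\qquad\sigma\in\{\pm1\}^n .$$
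A path is the case $J_1=0$. At rate $r_i>0$, the spin at $i$ is resampled from $\pi$ given the other spins. We call this Markov process an *Ising chain* and write $\lambda=1/t_{\rm rel}$ for its spectral gap.

Let $f$ be the $\pi$-density of the law at time $t$, started from $x$. Put
$$d_x(t)=\tfrac12\|f-1\|_{L^1(\pi)},\qquad \chi_x(t)=\|f-1\|_{L^2(\pi)} .$$
Let $t^x_{\rm mix}(\delta)=\inf\{t:d_x(t)\le\delta\}$ and $t_{\rm mix}=\max_xt^x_{\rm mix}$.

The *homogeneous cycle* has $J_i=\beta>0$ and $r_i=1$. Its gap is $\theta=1-\gamma$, where $\gamma=\tanh2\beta$ [LP, Ch. 15].

### The problems and the best previous results

**The limit profile.** What is the shape of the distance inside the cutoff window? For independent spins, the answer is due to Diaconis, Graham and Morrison [DGM]. For the homogeneous cycle with fixed $\beta>0$, the following was known.

- Lubetzky and Sly proved worst-case cutoff at $\frac1{2\theta}\log n$ [LS13], with an $O(1)$ window [LS16]. See also Cox, Peres and Steif [CPS].
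- They found the mixing time from the alternating state up to $O(\log\log n)$, and conjectured that this state is asymptotically fastest [LS21].
- Caddeo and Lubetzky [CL] found $t^x_{\rm mix}$ for every $x$ up to a factor $1+o(1)$, which proved that conjecture.

Recent curvature criteria of Pedrotti and Salez give bounded windows for high-temperature spin systems, but neither the location nor the profile; see the account in [SY, §1.3]. Profiles are known for the Curie–Weiss model [KP] and for symmetric exclusion [La, Ch]. To my knowledge, none was known for the Ising model on a lattice at any fixed $\beta>0$.

**The product condition.** Peres proposed that $\lambda\,t_{\rm mix}(1/4)\to\infty$ should characterize cutoff in natural families of chains, although it does not in general [LP, Ch. 18]. This is known for birth-and-death chains [DLP], walks on trees [BHP] and exclusion with reservoirs [Sa]. For Ising models with non-uniform couplings, cutoff was known under high-temperature hypotheses [LS14]. I know of no earlier criterion valid for all couplings on the cycle.

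### Results

We settle both problems for Ising chains. Define
$$e_i=\sigma_i\cosh J_i-\sigma_{i-1}\sinh J_i,\qquad F(v)=\operatorname{erf}\sqrt{v/8},$$
$$V_x(t)=\sum_{i\in[n]}\big(\mathbb E_x\,e_i(t)\big)^2+\sum_{1\le i<j\le n}\operatorname{Cov}_x\big(e_i(t),e_j(t)\big)^2 .$$
Section 3 expresses $V_x(t)$ explicitly through the kernel of one killed random walk.

**Theorem 1.** There are absolute constants $C,c>0$ such that, for every Ising chain, every $x$ and every $t\ge0$,
$$\big|d_x(t)-F(V_x(t))\big|\le Ce^{-c\lambda t}.$$

**Theorem 2.** For each $\delta\in(0,\frac12)$ there is $C_\delta$, depending only on $\delta$, such that $d_x(t)\le1-\delta$ implies $\chi_x(t+C_\delta/\lambda)\le\delta$. In particular,
$$t^x_{\rm mix}(\delta)-t^x_{\rm mix}(1-\delta)\le C_\delta\,t_{\rm rel}\qquad\text{for every }x .$$
A sequence of Ising chains has worst-case cutoff if and only if $\lambda\,t_{\rm mix}(1/4)\to\infty$.

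**Theorem 3.** Consider the homogeneous cycle.

**(a)** Let $\beta$ depend on $n$ arbitrarily, and put $N=ne^{-2\beta}$. There is worst-case cutoff if and only if $N\to\infty$. In that case, for each $u\in\mathbb R$,
$$\max_xd_x\Big(\frac{\frac12\log N+u}{\theta}\Big)\longrightarrow\operatorname{erf}\Big(\frac{e^{-u}}{\sqrt8}\Big).$$

**(b)** Let $n$ be even and let $\mathrm{alt}_i=(-1)^i$. Then $V_x(t)\ge V_{\rm alt}(t)$ for all $x$, all $\beta$ and all $t\ge1/\theta$.

**(c)** Fix $\beta>0$ and $\delta\in(0,1)$, and put $v=F^{-1}(\delta)$. As $n\to\infty$ through even integers, both $t^{\rm alt}_{\rm mix}(\delta)$ and $\min_xt^x_{\rm mix}(\delta)$ equal
$$\frac{\log n+2\beta-\log v}{4-2\theta}+o(1)\qquad\text{if }\theta\ge\tfrac23,$$
$$\frac1{4\theta}\Big(\log n-\tfrac32\log\log n+\log\frac{e^{4\beta}(2\theta/\gamma)^{3/2}}{32\sqrt\pi\,v}\Big)+o(1)\qquad\text{if }\theta<\tfrac23 .$$

Thus the alternating state is fastest up to an additive $o(1)$, where [CL] gives $o(\log n)$. We do not treat external fields or higher dimensions.

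### Method and credit

The starting point is the idea of Śniady [Śn]. In any nearest-neighbour coalescing system, however inhomogeneous, counting modulo 2 turns coalescence into annihilation. Multi-point quantities then become Pfaffians of two-point quantities. The identity allows coincident points, so one may take differences in each variable.

The backward histories of an Ising chain are killed coalescing walks, and a product of spins sees them modulo 2. We choose the differences $e_i$ so that their products form an orthogonal basis of $L^2(\pi)$. The Pfaffian identity then describes the whole density, and it shows that the density almost factorizes over blocks.

Pfaffian structure in such systems goes back to Felderhof [Fe] and to [TZ, GPTZ, GTZ]. We verify the identity we need by the uniqueness argument of [TZ, GPTZ]. Two kernels are needed on a ring, as in [PTZ]. Section 4 uses Davies' method of exponential weights [Da].

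Throughout, $C$ and $c$ are positive absolute constants that may change from line to line.

## 2. An orthogonal basis

The quantities $d_x,\chi_x,V_x,\lambda$ are continuous in the couplings, so we may assume that all $J_i>0$. Extend couplings, rates and configurations $n$-periodically to $\mathbb Z$. Put
$$\tau_i=\tanh J_i,\qquad s_i=\sqrt{1-\tau_i^2},\qquad y_0=0,\qquad y_i-y_{i-1}=-\log\tau_i,\qquad L=y_n .$$
Let $\rho(i,j)$ be the distance between $y_i$ and $y_j$ in $\mathbb R/L\mathbb Z$.

We have $s_i^2\le\min\{1,2(y_i-y_{i-1})\}$, so $\sum_{i\in[n]}s_i^2\le2L$. Also, the sum of $s_i^2$ over those $i$ with $y_i$ in a given interval of length $\ell$ is at most $1+2\ell$. The same holds with $y_{i-1}$ in place of $y_i$. Hence, for $\kappa>0$ and all $j$,
$$\sum_{i\in\mathbb Z}s_i^2\big(e^{-\kappa|y_i-y_j|}+e^{-\kappa|y_{i-1}-y_j|}\big)\le C_\kappa,\qquad\sum_{i\in[n]}s_i^2e^{-\kappa\rho(i,j)}\le C_\kappa.\tag{1}$$

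For sequences on $\mathbb Z$, define
$$(Rg)_i=\frac{g_i-\tau_ig_{i-1}}{s_i},\qquad w_i=\frac{1-\tau_i^2\tau_{i+1}^2}{r_is_i^2s_{i+1}^2},\qquad H=w^{-1}R^{\mathsf T}R,\qquad Q_t=e^{-tH}.$$
Thus $e_i=(R\sigma)_i$. The conditional mean of $\sigma_i$ given the other spins is
$$\tanh(J_i\sigma_{i-1}+J_{i+1}\sigma_{i+1})=\frac{\tau_is_{i+1}^2\sigma_{i-1}+\tau_{i+1}s_i^2\sigma_{i+1}}{1-\tau_i^2\tau_{i+1}^2}.$$
So the generator $\mathcal L$ satisfies $\mathcal L\sigma_i=-(H\sigma)_i$. Direct substitution shows that $R$ annihilates the sequence $(e^{-y_i})$, and that $H$ annihilates both sequences $(e^{\pm y_i})$.

Let $\mathbb P^\circ$ be the law of $(\sigma_0,\dots,\sigma_n)$ under which $\sigma_0$ and the products $\sigma_{i-1}\sigma_i$ are independent, with means $0$ and $\tau_i$. Then $\pi=\mathbb P^\circ(\,\cdot\mid\sigma_n=\sigma_0)$. Under $\mathbb P^\circ$, the $e_i$ are martingale differences with conditional variance 1, and $|e_i|\le2/s_i$.

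**Lemma 4.** The functions $e_I=\prod_{i\in I}e_i$, $I\subseteq[n]$, form an orthogonal basis of $L^2(\pi)$. Their squared norms are $1$ for even $|I|$ and $\tanh(L/2)$ for odd $|I|$.

*Proof.* Under $\mathbb P^\circ$, the conditional means of $\sigma_i$, $e_i\sigma_i$, $e_i^2\sigma_i$ given $\sigma_{i-1}$ are $\tau_i\sigma_{i-1}$, $s_i$, $-\tau_i\sigma_{i-1}$. Hence the transfer operators $g\mapsto\mathbb E^\circ[e_i^kg(\sigma_i)\mid\sigma_{i-1}]$, $k=0,1,2$, are upper triangular in the basis $(1,\sigma)$. Their diagonals are $(1,\tau_i)$, $(0,0)$ and $(1,-\tau_i)$.

Now $\mathbb E_\pi[e_Ie_{I'}]$ is the trace of a product of these operators, divided by $1+e^{-L}$. The trace is $0$ if $I\ne I'$, and is $1+(-1)^{|I|}e^{-L}$ if $I=I'$. ∎

## 3. The coefficients of the density are Pfaffians

Fix $x$. For $\zeta=\pm1$, let $x^\zeta$ agree with $x$ on $[n]$ and satisfy $x^\zeta_{u+n}=\zeta x^\zeta_u$. On the strip $u\le v\le u+n$, put
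$$A^\zeta(u,v)=\frac{e^{-(y_v-y_u)}+\zeta e^{-(L-y_v+y_u)}}{1+\zeta e^{-L}},\qquad Y^\zeta(u,v)=x^\zeta_ux^\zeta_v-A^\zeta(u,v).$$
Both functions are multiplied by $\zeta$ under $(u,v)\mapsto(v,u+n)$, and $Y^\zeta$ vanishes on the boundary of the strip.

Extend $Y^\zeta$ to $\mathbb Z^2$ by the rule $Y^\zeta(u,v+n)=-\zeta Y^\zeta(u,v)$. The extension is antisymmetric. The operator $Q_t\otimes Q_t$ preserves both this rule and antisymmetry.

Write $T=RQ_t$, and define
$$a_i=(Tx)_i\quad(i\in[n]),\qquad D^\zeta_{ij}=\big((T\otimes T)Y^\zeta\big)(i,j)-a_ia_j\quad(1\le i<j\le n).$$

For any complex arrays $z=(a,D)$ of this shape, let $\Psi_I(z)$ be the Pfaffian of the antisymmetric matrix with entries $a_ia_j+D_{ij}$ for $i<j$ in $I$. If $|I|$ is odd, border the matrix by a last column $(a_i)_{i\in I}$. Put $\Psi_\varnothing=1$.

**Lemma 5.** We have $\mathbb E_x\,e_I(t)=\Psi_I(a,D^\zeta)$, where $\zeta=(-1)^{|I|}$.

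*Proof.* On the strip, put $\Gamma=A^\zeta+(Q_t\otimes Q_t)Y^\zeta$. Then $\Gamma(u,u)=1$ and $\Gamma(v,u+n)=\zeta\Gamma(u,v)$. Since $H$ annihilates $e^{\pm y}$, we have $\partial_t\Gamma=-(H_u+H_v)\Gamma$ for $u<v<u+n$.

We claim that, for $u_1\le\dots\le u_k\le u_1+n$ and $\zeta=(-1)^k$,
$$\mathbb E_x\prod_{l=1}^k\sigma_{u_l}(t)=\operatorname{Pf}\big(\Gamma(u_l,u_m)\big)_{l<m},\tag{2}$$
where for odd $k$ the matrix is bordered by the column $((Q_tx)_{u_l})_l$. We use induction on $k$. The cases $k=0,1$ are immediate.

Both sides are invariant under the rotation $(u_1,\dots,u_k)\mapsto(u_2,\dots,u_k,u_1+n)$. Indeed, the rotation permutes the indices by a $k$-cycle, which has sign $-\zeta$, and multiplies one row and its column by $-\zeta$.

Suppose two points coincide modulo $n$. After a rotation, $u_l=u_{l+1}$ for some $l$. The corresponding rows agree outside their $2\times2$ block, whose upper entry is 1. So deleting these two points changes neither side, and the induction hypothesis applies.

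At every other tuple, both sides satisfy $\partial_t=-\sum_lH_{u_l}$. For the left side this follows from $\mathcal L\sigma_i=-(H\sigma)_i$. For the right side, each variable occurs in exactly one factor of each term of the Pfaffian. At $t=0$, rotate the tuple into $[n]$. Both sides then equal $\prod_l x_{u_l}$, because the Pfaffian with all upper entries 1 equals 1. The difference of the two sides thus solves a finite homogeneous linear system with zero initial data. This proves (2).

Now let $I=\{i_1<\dots<i_k\}\subseteq[n]$, and apply $R$ in each variable of (2). This is allowed because every tuple with $u_l\in\{i_l-1,i_l\}$ satisfies the ordering condition. The operators act factor by factor in the Pfaffian. Finally, $(R\otimes R)A^\zeta=0$, because each term of $A^\zeta$ contains $e^{-y_u}$ or $e^{-y_v}$. ∎

In particular, $a_i$ is the mean of $e_i(t)$, and $D^+_{ij}$ is the covariance of $e_i(t)$ and $e_j(t)$.

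We write $|\cdot|$ for Euclidean norms. Thus $|z|^2=\sum_i|a_i|^2+\sum_{i<j}|D_{ij}|^2$ and $|\Psi|^2=\sum_I|\Psi_I|^2$.

**Lemma 6.** For all complex arrays $z=(a,D)$ and $z'$, the following hold.

1. $|\Psi(z)|^2\le2e^{2|z|^2}$.
2. If $|z'-z|\le1$, then $|\Psi(z')-\Psi(z)|\le Ce^{2|z|^2}|z'-z|$.
3. If $|z|\le1$, then $\Psi(z)$ is within $C|z|^2$ of the vector with entries $1,a_i,D_{ij}$ at $\varnothing,\{i\},\{i,j\}$ and $0$ elsewhere.
4. Suppose that $i<j$ and $D_{ij}=0$ for all $i\in I$, $j\in I'$. Then $\Psi_{I\cup I'}=\Psi_I\Psi_{I'}$.

*Proof.* Every complex antisymmetric matrix $M$ satisfies
$$\sum_{|S|\text{ even}}|\operatorname{Pf}M_S|^2=\det(1+M^*M)^{1/2}.$$
Indeed, the left side is the squared norm of the exponential of the 2-form $M$ in the exterior algebra. So both sides are invariant under $M\mapsto UMU^{\mathsf T}$ for unitary $U$. They agree on the normal form consisting of $2\times2$ blocks and zeros.

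Take for $M$ the full bordered $(n+1)\times(n+1)$ matrix, so that the left side is $|\Psi(z)|^2$. Write $M=M_0+M_1$, where $M_1$ contains the $D_{ij}$. The upper entries of $M_0$ are $a_ia_j$, with $a_{n+1}=1$, so $\operatorname{Pf}(M_0)_S=\prod_{i\in S}a_i$.

We have $M^*M\le2M_0^*M_0+2M_1^*M_1$. Also $\det(1+X+X')\le\det(1+X)e^{\operatorname{Tr}X'}$ for positive semidefinite $X,X'$. Applying the identity again, to $\sqrt2M_0$, gives
$$|\Psi(z)|^2\le\det(1+2M_0^*M_0)^{1/2}e^{2|D|^2}\le\sqrt2\prod_{i\le n}\big(1+\sqrt2|a_i|^2\big)\,e^{2|D|^2}.$$
This proves part 1. Parts 2 and 3 follow from Cauchy's estimates on complex lines, since the vector in part 3 is the first-order Taylor polynomial of $\Psi$ at 0.

The expansion of the Pfaffian of a sum gives
$$\Psi_I=\sum_{S\subseteq I,\ |S|\text{ even}}(-1)^{\#\{(i,j):\ i\in I\setminus S,\ j\in S,\ i<j\}}\operatorname{Pf}D_S\prod_{i\in I\setminus S}a_i .$$
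Apply this to $I\cup I'$ in part 4. A set $S$ contributes only if $S\cap I$ and $S\cap I'$ both have even size. In that case the Pfaffian and the sign both factorize. ∎

## 4. A kernel bound that is uniform in the couplings

Put $\alpha=1/16$.

**Lemma 7.** There is an absolute $C_0\ge1$ such that, for $\lambda t\ge1$ and $\varepsilon:=C_0e^{-\lambda t/4}$,
$$\sum_{u\in\mathbb Z}|T(i,u)|\,e^{\alpha|y_u-y_i|}\le\varepsilon s_i\qquad\text{for all }i.$$

*Proof.* Let $\|\cdot\|$ be the norm of $\ell^2(\mathbb Z)$, and let $\|g\|_w^2=\sum_j w_j|g_j|^2$. We first show that, for $g\in\ell^2(\mathbb Z)$,
$$\|Rg\|^2\ge\lambda\|g\|_w^2,\qquad\|Rg\|^2\ge\frac12\sum_j\frac{1-\tau_j}{1+\tau_j}|g_{j-1}|^2.\tag{3}$$

On periodic sequences, $H$ is self-adjoint for the weights $w$. Its eigenvalues are those of $-\mathcal L$ on the span of the mean-zero functions $\sigma_j$, so they are at least $\lambda$. Apply this to the periodic sequence $(\sum_k|g_{j+kn}|^2)^{1/2}$. The triangle inequality in $\ell^2$ then gives the first bound.

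The second bound follows by summing the identity
$$|(Rg)_j|^2=\frac{|g_j|^2-|g_{j-1}|^2}2+\frac{\tau_j}{s_j^2}|g_j-g_{j-1}|^2+\frac{1-\tau_j}{2(1+\tau_j)}\big(|g_j|^2+|g_{j-1}|^2\big).$$

Fix $i$, and put $\omega_u=e^{-|y_u-y_i|}$ and $R_\pm=\omega^{\pm1/8}R\,\omega^{\mp1/8}$. Since $\tau^{7/8}-\tau\le(1-\tau)/8$,
$$|((R_\pm-R)g)_j|\le\frac{1-\tau_j}{8s_j}|g_{j-1}|.$$
By (3), $\|(R_\pm-R)g\|\le\frac{\sqrt2}8\|Rg\|$.

The bounded operator $\widetilde H=\omega^{1/8}H\omega^{-1/8}$ satisfies $\langle\widetilde Hg,g\rangle_w=\langle R_+g,R_-g\rangle$. This differs from $\|Rg\|^2$ by at most $\frac25\|Rg\|^2$. For complex $t'$ with $|t'-t|\le t/4$, it follows that
$$\operatorname{Re}\big(t'\langle\widetilde Hg,g\rangle_w\big)\ge\Big(\frac{3t}4-\frac25\cdot\frac{5t}4\Big)\|Rg\|^2\ge\frac{\lambda t}4\|g\|_w^2 .$$
Hence $\|e^{-t'\widetilde H}\|_{w\to w}\le e^{-\lambda t/4}$, and Cauchy's estimate gives
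$$\|\widetilde He^{-t\widetilde H}\|_{w\to w}\le4t^{-1}e^{-\lambda t/4}.\tag{4}$$

For $0<\kappa\le1$ we have $|(R\omega^\kappa)_j|\le2s_j\max(\omega_j^\kappa,\omega_{j-1}^\kappa)$. So (1) and (3) give $\|\omega^\kappa\|_w^2\le C_\kappa/\lambda$.

Finally, let $g$ be finitely supported with $|g|\le\omega^{-1/16}$. The bounded sequence $p_j=(Tg)_j/s_j$ satisfies $p_j-\tau_{j+1}p_{j+1}=w_j(HQ_tg)_j$. Telescoping gives $p_i=\sum_{j\ge i}\omega_jw_j(HQ_tg)_j$. By Cauchy–Schwarz and (4),
$$|p_i|\le\|\omega^{7/8}\|_w\cdot4t^{-1}e^{-\lambda t/4}\cdot\|\omega^{1/16}\|_w\le\frac{C}{\lambda t}e^{-\lambda t/4}.$$
Take the supremum over $g$. ∎

From now on, $D=D^+$, $z=(a,D)$, $z^-=(a,D^-)$ and $V=V_x(t)=|z|^2$.

**Lemma 8.** For $\lambda t\ge1$,
$$|a_i|\le\varepsilon s_i,\qquad|D_{ij}|\le3\varepsilon^2s_is_je^{-\alpha\rho(i,j)}.\tag{5}$$
If also $L\ge1$ and $\varepsilon\le1$, then $|z^--z|\le C\varepsilon(1+\sqrt V)$.

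*Proof.* The bound on $a_i$ is immediate. Lemma 7 also shows that, if $G$ is 1-Lipschitz in each variable, then
$$|Z(u,v)|\le e^{-\alpha G(y_u,y_v)}\text{ on }\mathbb Z^2\quad\Longrightarrow\quad|((T\otimes T)Z)(i,j)|\le\varepsilon^2s_is_je^{-\alpha G(y_i,y_j)}.\tag{6}$$

Let $Z^\zeta=Y^\zeta-x^\zeta\otimes x^\zeta$ and $K^\zeta=(T\otimes T)Z^\zeta$. Put $G_1=\min(y_v-y_u,\,L-y_v+y_u)$. On the strip, $Z^\zeta=-A^\zeta$ and
$$|A^-|=\frac{|\sinh(L/2-y_v+y_u)|}{\sinh(L/2)}\le\frac{\cosh(L/2-y_v+y_u)}{\cosh(L/2)}=A^+\le\min(1,2e^{-G_1}).$$
Off the strip, $G_1<0$ and $|Z^\zeta|\le3$. So $|Z^\zeta|\le3e^{-\alpha G_1}$ everywhere. By (6),
$$|K^\zeta_{ij}|\le3\varepsilon^2s_is_je^{-\alpha\rho(i,j)}\qquad(1\le i<j\le n).\tag{7}$$
Since $D=K^+$, this proves (5).

Now let $L\ge1$ and $\varepsilon\le1$. For $u,v\in[n]$, the formula for $A^\zeta$ gives $|Z^+-Z^-|\le4e^{-(L-|y_v-y_u|)}$. Put $G_2=\min(y_u,L-y_u,y_v,L-y_v)$, which is nonpositive outside $[n]^2$. Then $|Z^+-Z^-|\le6e^{-\alpha G_2}$ everywhere. Multiplying the bounds from (6) and (7) gives
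$$|K^+_{ij}-K^-_{ij}|^2\le36\varepsilon^4s_i^2s_j^2e^{-\alpha\rho(i,j)}\big(e^{-\alpha\rho(i,0)}+e^{-\alpha\rho(j,0)}\big).$$
By (1), the sum over $1\le i<j\le n$ is at most $C\varepsilon^4$.

In the same way, $a^-_i=(Tx^-)_i$ satisfies $|a^-_i-a_i|\le2\varepsilon s_ie^{-\alpha\rho(i,0)}$ on $[n]$, so $|a^--a|\le C\varepsilon$. The lemma follows from $D^-_{ij}=K^-_{ij}+a_i^-a_j^--a_ia_j$. ∎

## 5. Proofs of Theorems 1 and 2

**Proposition 9.** There is an absolute $\varepsilon_0>0$ such that, whenever $\varepsilon=C_0e^{-\lambda t/4}<\varepsilon_0$,
$$\chi_x(t)^2\le Ce^{CV},\qquad|d_x(t)-F(V)|\le Ce^{CV}\varepsilon^{1/6}.$$

*Proof.* By Lemmas 4 and 5,
$$f=\sum_{|I|\text{ even}}\Psi_I(z)\,e_I+\coth(L/2)\sum_{|I|\text{ odd}}\Psi_I(z^-)\,e_I.\tag{8}$$

**Step 0: short cycles.** Suppose $L\le1/\varepsilon$. Since $|Y^\zeta|\le2$, Lemma 7 gives $|D^\zeta_{ij}|\le3\varepsilon^2s_is_j$. Using $\sum_{i\in[n]} s_i^2\le2L$, we get $|a|^2\le2L\varepsilon^2$ and $|z|^2,|z^-|^2\le C\varepsilon$.

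For odd $|I|$ we have $\Psi_I(0,D^-)=0$. Hence Lemma 6(2) gives
$$\chi_x(t)^2\le C|z|^2+C\coth(L/2)|a|^2\le C\varepsilon+C(2+L)\varepsilon^2\le C\varepsilon .$$
Both $d_x(t)$ and $F(V)$ are then $O(\sqrt\varepsilon)$, as required.

From now on, assume $L>1/\varepsilon$, so that $\coth(L/2)=1+O(\varepsilon)$. The bound on $\chi_x(t)$ follows from (8) and Lemmas 6(1) and 8. The other bound is trivial unless $V\le\log(1/\varepsilon)$, so we assume this too.

**Step 1: blocks.** Write $D_{ji}=D_{ij}$ for $i<j$, and put $m_j=a_j^2+\sum_{i\ne j}D_{ij}^2$. By (1) and (5),
$$m_j\le C\varepsilon^2s_j^2\le\varepsilon,\qquad\sum_jm_j\le2V.\tag{9}$$

Let $p$ be the largest index with $y_p\le L-1/\varepsilon$, so that $0\le p<n$. Split $\{1,\dots,p\}$ greedily into intervals, called blocks, each of $m$-mass at most $2\varepsilon$ and all but the last of $m$-mass at least $\varepsilon$. There are at most $1+2V/\varepsilon$ blocks.

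Form $\tilde z$ from $z$ by keeping $a_i$ for $i\le p$, keeping $D_{ij}$ when $i$ and $j$ lie in one block, and setting all other entries to zero. There are two kinds of deleted entries.

- Entries with an index larger than $p$ have total squared size at most $C\varepsilon^2(1+2/\varepsilon)\le C\varepsilon$.
- If $i$ and $j$ lie in different blocks, each closed arc joining them contains the last site of a block. So $\rho(i,j)=\rho(i,k)+\rho(k,j)$ for one such site $k$. By (1) and (5), the pairs associated with a given $k$ contribute at most $C\varepsilon^4$.

Let $V_b\le2\varepsilon$ be the squared norm of the part of $\tilde z$ in block $b$, and put $\widetilde V=\sum_bV_b$. We have shown that
$$|z-\tilde z|^2=V-\widetilde V\le C\varepsilon.\tag{10}$$

**Step 2: factorization.** Put
$$U_b=\sum_{\varnothing\ne I\subseteq b}\Psi_I(\tilde z)e_I,\qquad S_b=\sum_{j\in b}a_je_j+\sum_{i<j\text{ in }b}D_{ij}e_ie_j,\qquad\Pi=\prod_b(1+S_b).$$
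Let $\|\cdot\|_*$ be the Euclidean norm of the coefficients in the basis $(e_I)$. It dominates the $L^2(\pi)$ norm, and it is multiplicative over distinct blocks.

By Lemma 6(4), $\sum_I\Psi_I(\tilde z)e_I=\prod_b(1+U_b)$. So (8), (10) and Lemmas 6(1), 6(2) and 8 give
$$\Big\|f-\prod_b(1+U_b)\Big\|_*\le Ce^{CV}\sqrt\varepsilon .$$

By Lemma 6(3), $\|U_b-S_b\|_*^2\le CV_b^2$, and both $\|U_b\|_*^2$ and $\|S_b\|_*^2$ are at most $CV_b$. For a nonempty set $\mathcal B$ of blocks, telescoping and Cauchy–Schwarz give
$$\Big\|\prod_{b\in\mathcal B}U_b-\prod_{b\in\mathcal B}S_b\Big\|_*^2\le|\mathcal B|\sum_{b\in\mathcal B}CV_b^2\prod_{b'\in\mathcal B\setminus\{b\}}CV_{b'} .$$
Different sets $\mathcal B$ involve disjoint sets of basis elements. Summing over $\mathcal B$ and using $|\mathcal B|\le2^{|\mathcal B|-1}$, we get
$$\Big\|\prod_b(1+U_b)-\Pi\Big\|_*^2\le Ce^{CV}\sum_bV_b^2\le Ce^{CV}\varepsilon.$$
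Therefore $\|f-\Pi\|_{L^2(\pi)}\le Ce^{CV}\sqrt\varepsilon$.

Let $\varphi(u)=\min\{1,(1-u)_+\}$. This function is bounded and 1-Lipschitz, and $d_x(t)=\mathbb E_\pi\varphi(f)$. The product $\Pi$ depends only on $\sigma_0,\dots,\sigma_p$. The $\pi$-law of these spins has $\mathbb P^\circ$-density
$$\frac{1+\sigma_0\sigma_pe^{-(L-y_p)}}{1+e^{-L}}=1+O(\varepsilon).$$
Hence
$$|d_x(t)-\mathbb E^\circ\varphi(\Pi)|\le Ce^{CV}\sqrt\varepsilon.\tag{11}$$

**Step 3: fourth moments.** We now work under $\mathbb P^\circ$. The $S_b$ are martingale differences with deterministic conditional variances $V_b$. This holds because the $e_I$, $I\subseteq b$, are orthonormal given the spins before $b$, as one sees by integrating out the spins from right to left.

Burkholder's inequality [Bu] states that a Hilbert-space-valued martingale started at 0 satisfies $\mathbb E|M_k|^4\le C\,\mathbb E(\sum_{j\le k}|\Delta M_j|^2)^2$. For predictable vectors $\xi_j$, the sum $\sum_j|\xi_j|^2(e_j^2-1)$ has orthogonal increments, and the conditional mean of $e_j^4$ is at most $4/s_j^2$. Thus
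$$\mathbb E^\circ\Big|\sum_j\xi_je_j\Big|^4\le C\,\mathbb E^\circ\Big(\sum_j|\xi_j|^2\Big)^2+C\sum_js_j^{-2}\,\mathbb E^\circ|\xi_j|^4.\tag{12}$$

Write $S_b=\sum_{j\in b}\xi_je_j$, where $\xi_j=a_j+\sum_{i\in b,\,i<j}D_{ij}e_i$. Let $\mu_j=\mathbb E^\circ\xi_j^2$, so that $\mu_j\le m_j$ and $\sum_{j\in b}\mu_j=V_b$. Applying (12) to $\xi_j-a_j$, and using (5) and (9), gives
$$\mathbb E^\circ\xi_j^4\le C\mu_j^2+C\sum_{i\in b,\,i<j}s_i^{-2}D_{ij}^4\le C\varepsilon^2s_j^2\mu_j .$$
Next apply (12) to the vector $(\xi_j-a_j)_{j\in b}$. In it, the coefficient of $e_i$ has squared norm at most $m_i\le C\varepsilon^2s_i^2$. This gives
$$\mathbb E^\circ\Big(\sum_{j\in b}\xi_j^2\Big)^2\le CV_b^2+C\varepsilon^2V_b .$$
A third application of (12), followed by Cauchy–Schwarz, yields
$$\mathbb E^\circ S_b^4\le C\varepsilon V_b,\qquad\mathbb E^\circ|S_b|^3\le C\sqrt\varepsilon\,V_b.\tag{13}$$

**Step 4: Gaussian approximation.** By (13), all $|S_b|\le\frac12$ outside an event of probability at most $C\varepsilon V$. When they are,
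$$\Big|\log\Pi-\sum_bS_b+\frac{\widetilde V}2\Big|\le\frac12\Big|\sum_b(S_b^2-V_b)\Big|+\sum_b|S_b|^3 .$$
The $S_b^2-V_b$ are martingale differences, so the right side has mean at most $C(1+V)\sqrt\varepsilon$. The function $\psi(u)=(1-e^{u-\widetilde V/2})_+$ is bounded and 1-Lipschitz. Hence
$$\Big|\mathbb E^\circ\varphi(\Pi)-\mathbb E^\circ\psi\Big(\sum_bS_b\Big)\Big|\le C(1+V)\sqrt\varepsilon .$$

Convolve $\psi$ with a centred Gaussian of standard deviation $\varepsilon^{1/6}$. This changes it by at most $\varepsilon^{1/6}$, and the result has third derivative $O(\varepsilon^{-1/3})$.

Following Lindeberg, replace the $S_b$ one at a time, starting from the last, by independent $\mathcal N(0,V_b)$ variables. The first two conditional moments match at each step. By Taylor's formula and (13), the total error is at most $C\varepsilon^{-1/3}\sqrt\varepsilon\,V$.

Finally, $\mathbb E\,\psi(\mathcal N(0,\widetilde V))=F(\widetilde V)$, and $|F(V)-F(\widetilde V)|\le C\sqrt\varepsilon$ by (10). Together with (11), this proves the proposition. ∎

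**Proof of Theorem 1.** By enlarging $C$, we may assume $\varepsilon<\varepsilon_0$. Let $K=c\log(1/\varepsilon)$, with $c$ so small that the error in Proposition 9 is at most $C\varepsilon^{1/12}$ when $V\le K$. This settles the case $V_x(t)\le K$.

Suppose $V_x(t)>K$. The function $V_x$ is continuous, and it tends to 0 at infinity by Lemma 4. Choose $t'>t$ with $V_x(t')=K$. Proposition 9 at time $t'$ gives
$$d_x(t)\ge d_x(t')\ge F(K)-C\varepsilon^{1/12}.$$
Since $F(K)\ge1-e^{-K/8}$, both $d_x(t)$ and $F(V_x(t))$ lie within $C\varepsilon^c$ of 1. ∎

**Proof of Theorem 2.** Suppose $d_x(t)\le1-\delta$. Put $t_1=t+u/\lambda$, where $u=u(\delta)$ is so large that $C_0e^{-u/4}<\varepsilon_0$ and the error in Theorem 1 at time $t_1$ is at most $\delta/2$. Then $F(V_x(t_1))\le1-\delta/2$. So $V_x(t_1)$ is bounded in terms of $\delta$ alone, and by Proposition 9 so is $\chi_x(t_1)$. The first assertion now follows from $\chi_x(t_1+s)\le e^{-\lambda s}\chi_x(t_1)$.

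The window bound follows because $d_x\le\chi_x$. Maximizing over $x$ shows that the product condition implies cutoff. The converse follows from the standard bound $t_{\rm mix}(\delta)\ge\lambda^{-1}\log\frac1{2\delta}$. ∎

## 6. The homogeneous cycle: proof of Theorem 3

Here $w=\cosh2\beta$, and $H$ is the convolution with symbol $h(k)=1-\gamma\cos k$. Note that $w\theta=e^{-2\beta}$ and $w(1+\gamma)=e^{2\beta}$.

Let $\nu$ be the probability measure on $q\in\frac{2\pi}n\{0,\dots,n-1\}$ with masses $n^{-2}|\sum_{j\in[n]}x_je^{\mathrm iqj}|^2$. Then
$$|a|^2=nw\int h(q)e^{-2th(q)}\,d\nu(q).$$
Assume throughout that $t\ge1/\theta$. The function $b\mapsto be^{-2tb}$ then decreases on $[\theta,1+\gamma]$, so
$$ne^{2\beta}e^{-2(1+\gamma)t}\le|a|^2\le Ne^{-2\theta t}.\tag{14}$$
The alternating state attains the lower bound, and the all-plus state attains the upper bound.

### Part (a)

Let $s=1/\cosh\beta$. The kernel $Q_t$ is nonnegative, with row sums $e^{-\theta t}$. Write $T=RQ_{1/\theta}Q_{t-1/\theta}$ and apply Lemma 7 at time $1/\theta$. This gives $\sum_u|T(i,u)|\le Cse^{-\theta t}$, and hence $|D_{ij}|\le Cs^2e^{-2\theta t}$.

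Combining this with (5) gives $D_{ij}^2\le Cs^4e^{-3\theta t}e^{-\alpha\rho(i,j)/2}$. By (1), $|D|^2\le Cns^2e^{-3\theta t}\le CNe^{-3\theta t}$. Therefore, uniformly in $n$ and $\beta$,
$$\max_xV_x(t)=Ne^{-2\theta t}\big(1+O(e^{-\theta t})\big).$$
If $N\to\infty$, Theorem 1 gives the stated profile. If $N$ is bounded along a subsequence, then so is $\theta\,t_{\rm mix}(1/4)$, and there is no cutoff.

### Part (b)

For $0<\ell<n$, put $\overline D(\ell)=\frac1n\sum_{i\in[n]}\operatorname{Cov}_x(e_i(t),e_{i+\ell}(t))$. For $k\in\mathcal K=\{(2j+1)\pi/n:0\le j<n\}$ and any sequence $g$, put
$$\widehat g(k)=\sum_{\ell=1}^{n-1}g(\ell)\sin k\ell,$$
and abbreviate the transform of $\overline D$ to $\widehat D$. Since $\overline D(\ell)=\overline D(n-\ell)$, Cauchy–Schwarz and Parseval give
$$|D|^2\ge\frac n2\sum_{\ell=1}^{n-1}\overline D(\ell)^2=\frac12\sum_{k\in\mathcal K}\widehat D(k)^2.\tag{15}$$
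Equality holds for the alternating state, whose covariances are translation invariant.

Suppose $g(0)=g(n)=1$ and $g(\ell-1)+g(\ell+1)=2\eta\,g(\ell)$ for $0<\ell<n$, where $\eta\ne\cos k$. Summation by parts gives
$$\widehat g(k)=\frac{\sin k}{\eta-\cos k}.$$
This applies to $\cos q\ell$ with $\eta=\cos q$, and to $A^+(0,\ell)$ with $\eta=1/\gamma$.

The average $\frac1n\sum_{i\in[n]}Y^+(i,i+\ell)$ is odd and $n$-antiperiodic in $\ell$. For $0\le\ell\le n$ it equals $\int\cos q\ell\,d\nu-A^+(0,\ell)$. Its transform is therefore
$$\int\frac{\sin k}{\cos q-\cos k}\,d\nu-\frac{\gamma\sin k}{h(k)}=\frac{\sin k}{h(k)}\int\frac{h(q)}{\cos q-\cos k}\,d\nu .$$
Applying $T\otimes T$ to $Y^+$ multiplies this transform by $wh(k)e^{-2th(k)}$. Also,
$$\frac1n\sum_{i\in[n]}(Tx)_i(Tx)_{i+\ell}=w\int h(q)e^{-2th(q)}\cos q\ell\,d\nu .$$
Subtracting the two transforms, we obtain
$$\widehat D(k)=-w\gamma\sin k\int W\big(h(k),h(q)\big)\,d\nu(q),$$
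where
$$W(p,b)=b\,\frac{e^{-2tp}-e^{-2tb}}{b-p}=b\int_0^{2t}e^{-(2t-u)p-ub}\,du>0 .$$

We claim that $W(p,b)$ is nonincreasing in $b$ for $p,b\ge\theta$. We have $\partial_b\log W=1/b-m$, where $m$ is the mean of the density proportional to $e^{-u(b-p)}$ on $[0,2t]$.

If $b\le p$, then $m\ge t\ge1/b$. If $b>p$, put $\xi=2t(b-p)$. Since $e^\xi-1\ge\xi+\xi^2/2$ and $1/t\le\theta\le p$,
$$m=2t\Big(\frac1\xi-\frac1{e^\xi-1}\Big)\ge\frac{2t}{\xi+2}=\frac1{b-p+1/t}\ge\frac1b .$$
This proves the claim.

Consequently, every $|\widehat D(k)|$ is minimized when $\nu$ is the point mass at $q=\pi$, which is the case of the alternating state. Together with (14) and (15), this proves (b).

### Part (c)

The equality cases above give the exact formula
$$V_{\rm alt}(t)=ne^{2\beta}e^{-2(1+\gamma)t}+\frac{e^{4\beta}}2\sum_{k\in\mathcal K}\tan^2\frac k2\,\Big(e^{-2th(k)}-e^{-2t(1+\gamma)}\Big)^2 .$$

Fix $\beta$, let $t$ be of order $\log n$, and take the representatives $k\in(-\pi,\pi)$. By the integral form of $W$, each summand is $O(t^2e^{-4th(k)})$. So frequencies bounded away from 0 are negligible. The mesh $2\pi/n$ is $o(t^{-1/2})$, and Laplace's method shows that the second term is asymptotic to
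$$\frac{ne^{4\beta}e^{-4\theta t}}2\int_{\mathbb R}\frac{k^2}4e^{-2\gamma tk^2}\,\frac{dk}{2\pi}.$$
Hence
$$V_{\rm alt}(t)=ne^{2\beta}e^{-(4-2\theta)t}+(1+o(1))\,\frac{ne^{4\beta}e^{-4\theta t}}{32\sqrt\pi\,(2\gamma t)^{3/2}} .$$
The first term dominates if $\theta\ge\frac23$, and the second dominates if $\theta<\frac23$.

For any $v>0$, let $t_n(v)$ be the expression in (c) without its $o(1)$ term. Substitution gives $V_{\rm alt}(t_n(v))\to v$. By Theorem 1 and part (b), both $d_{\rm alt}(t_n(v))$ and $\min_xd_x(t_n(v))$ tend to $F(v)$. These distances are nonincreasing in time, and $F$ is continuous and strictly increasing. This proves (c). ∎
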